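\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{remk}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}

\title{Signatures of dihedral covers and topologically slice knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-colored knot with irregular dihedral cover $M$. For $K$ homotopy ribbon and $p$ odd and square-free, Geske, Kjuchukova and Shaneson bounded the signature defect $\Xi_p(K)$ of a suitable coloring by $\rk H_1(M)+\frac{p-1}{2}$. We prove this bound for all {\it topologically slice} knots and all odd $p$, and we show that it is sharp. The main step is to establish the Casson--Gordon ribbon inequality for every topological rational homology ball and for characters of every order. It also follows that topologically homology cobordant lens spaces are homeomorphic, and that the linking form does not determine a topological rational homology cobordism class.
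\end{abstract}

\maketitle

\section{Introduction}

We prove a signature inequality for topological four-manifolds and use it to remove the ribbon hypothesis from the dihedral obstruction of Geske, Kjuchukova and Shaneson~\cite{GKS}. Three- and four-manifolds are compact, oriented and topological, and slice disks are locally flat.

First, let $\alpha:H_1(\Sigma)\to U(1)$ be a character of a rational homology sphere. Put $\eta(\Sigma,\alpha)=\dim_\C H^1(\Sigma;\C_\alpha)$, and let $\sigma(\Sigma,\alpha)$ be the Casson--Gordon invariant~\cite{CG,APS}. We normalize it so that
\begin{equation}\label{cg}
\sigma_\psi(W)-\sigma(W)=\sum_i\sigma(\Sigma_i,\psi|_{\Sigma_i})
\end{equation}
for a four-manifold $W$ with boundary $\bigsqcup\Sigma_i$ and a character $\psi$ of $H_1(W)$ of finite order. Here $\sigma_\psi$ is the signature with coefficients in $\C_\psi$. No smooth structure is needed in~(\ref{cg}), since $\Omega_4^{\rm Top}(B\Z_m)\otimes\mathbb Q$ is generated by $\C P^2$.

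\begin{thm}\label{main}
Let $W$ be a connected topological four-manifold, and let $\psi$ be any character of $H_1(W)$.
\begin{enumerate}[(a)]
\item Suppose that $\Sigma=\partial W$ is a rational homology sphere, that $b_1(W)=0$, and that the intersection form of $W$ is negative definite, possibly of rank zero. If $\alpha=\psi|_\Sigma$ is nontrivial, then $\sigma(\Sigma,\alpha)\geq-1-\eta(\Sigma,\alpha)$. In particular, if $W$ is a rational homology ball, then
\begin{equation}\label{cgineq}
|\sigma(\Sigma,\alpha)|\leq 1+\eta(\Sigma,\alpha).
\end{equation}
\item Suppose that $W$ is an integral homology cobordism between rational homology spheres $\Sigma_0$ and $\Sigma_1$. Then
$$|\sigma(\Sigma_1,\psi)-\sigma(\Sigma_0,\psi)|\leq\eta(\Sigma_0,\psi)+\eta(\Sigma_1,\psi).$$
\end{enumerate}
\end{thm}

When $\pi_1(\Sigma)$ surjects onto $\pi_1(W)$, inequality~(\ref{cgineq}) follows from an Euler characteristic count. This is the ribbon obstruction of Casson and Gordon~\cite{CG}. For branched covers of general slice disks, it is known when $\alpha$ has {\it prime power} order~\cite{CG,Gil,FG}. Other orders have been reached by gauge theory, for smooth $W$ and for spherical space forms and related boundaries~\cite{FS,Mat,Rub}. We know of no earlier such result in the topological category. In higher dimensions, homology cobordism invariance fails at those orders~\cite{CR}.

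Our second result concerns the signature defect $\Xi_p(K,\rho)$ of a knot $K$ with a $p$-coloring $\rho$, where $p>1$ is odd. This invariant was introduced in~\cite{Kj} and extended in~\cite{GKS}; we recall it in Section~\ref{dihedral}. Let $\Sigma$ be the double branched cover of $K$, and let $M$ be the irregular dihedral cover determined by $\rho$. The coloring induces a character $\alpha$ of $H_1(\Sigma)$ of order $p$, and every character of order $p$ comes from a coloring.

\begin{thm}\label{formula}
Whenever $\Xi_p(K,\rho)$ is defined,
$$\Xi_p(K,\rho)=-\frac{p-1}{2}\,\sigma(K)-\sum_{j=1}^{(p-1)/2}\sigma(\Sigma,\alpha^j),\qquad
\rk H_1(M)=\sum_{j=1}^{(p-1)/2}\eta(\Sigma,\alpha^j).$$
\end{thm}

This is a standard eigenspace computation, which we include to connect the two subjects.

Our third result is the improvement of~\cite[Theorem 3]{GKS}. Given a slice disk $D$ for $K$, let $W_D$ be the double cover of $B^4$ branched along $D$, and let $H_D$ be the kernel of $H_1(\Sigma)\to H_1(W_D)$.

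\begin{thm}\label{slice}
Let $p>1$ be odd, and let $D$ be any topological slice disk for $K$. For every $p$-coloring $\rho$ whose character is trivial on $H_D$, the invariant $\Xi_p(K,\rho)$ is defined and
\begin{equation}\label{ineq}
|\Xi_p(K,\rho)|\leq\rk H_1(M)+\frac{p-1}{2}.
\end{equation}
This applies to every coloring that extends over $D$. If $p$ is square-free and $K$ is $p$-colorable, it applies to at least one coloring. For every odd $p>1$ and every $k\geq0$, equality is attained by a ribbon knot with $\rk H_1(M)=k\frac{p-1}{2}$.
\end{thm}

In~\cite{GKS}, the bound~(\ref{ineq}) is proved for homotopy ribbon knots and square-free $p$, and it is proposed as a way to find slice knots which are not ribbon; see also~\cite{CK} and~\cite[Section 7.1]{KO}. Theorem~\ref{slice} shows that a knot which fails this test is not even topologically slice. For $p$ a prime power, the bound can be deduced from Theorem~\ref{formula} and~\cite{CG,Gil,FG}. The other values of $p$ require Theorem~\ref{main}.

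Theorem~\ref{main} has two further consequences.

\begin{cor}\label{lens}
\begin{enumerate}[(a)]
\item If two three-dimensional lens spaces are topologically integral homology cobordant, then there is an orientation-preserving homeomorphism between them.
\item The lens spaces $L(\ell^2,1)$, for $\ell$ an odd prime, are linearly independent in the topological rational homology cobordism group. Hence the linking form homomorphism from this group to the Witt group $W(\mathbb Q/\Z)$ has a kernel of infinite rank.
\end{enumerate}
\end{cor}

Part (a) was known for fundamental groups of prime power order~\cite{GL}, and in the smooth category. The homomorphism in (b) was conjectured to be an isomorphism; see~\cite{KL}, and~\cite{St} for a recent discussion.

To prove Theorem~\ref{main} we count reducible flat connections on a finite complex homotopy equivalent to $W$. The count by cones on complex projective spaces comes from smooth gauge theory~\cite{Don,FS}, where Donaldson~\cite{Don} also showed that the reducibles have coherent signs. Discarding half of an obstruction bundle along an isotropic section is an idea from the theory of Calabi--Yau fourfolds~\cite{BJ,OT}. Degree arguments on products of unitary groups go back to~\cite{GR}, and almost flat bundles to~\cite{CGM}. Our versions of these arguments are finite-dimensional and are proved below.

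\section{Twisted signatures of topological four-manifolds}\label{four}

Here we prove Theorem~\ref{main}. Fix a connected four-manifold $W$ with $b_1(W)=0$, whose boundary is a nonempty union of rational homology spheres, and fix a character $\psi$ of $H_1(W)$.

Choose a finite simplicial pair $(\Delta,A)$ homotopy equivalent to $(W,\partial W)$, as we may by~\cite{West}. Order its vertices, and represent the fundamental class by a relative cycle $\mu=\sum\mu_\tau\tau$. Choose a set $\Gamma$ of edges outside $A$ which forms a maximal tree in $\Delta/A$. Then $|\Gamma|$ is the number of vertices outside $A$, and the components of $A\cup\Gamma$ correspond to those of $\partial W$. Let $n_1$ be the number of edges outside $A\cup\Gamma$, and let $n_2,n_3$ be the numbers of $2$- and $3$-simplices outside $A$. When working in one simplex, we label its vertices $0,1,\dots$ in order.

\begin{defn}
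A {\it connection} $g$ on a Euclidean space $V$ assigns to each oriented edge an element $g_{ij}=g_{ji}^{-1}\in O(V)$. We set $g_{ii}=1$. The connection is {\it flat} if $g_{ij}g_{jk}=g_{ik}$ on every $2$-simplex, in which case it is a local system.
\end{defn}

Let $C^k(V)$ be the Euclidean space of $V$-valued functions on the $k$-simplices which vanish on $A$. For any connection $g$, put
$$(\delta_ga)_{0\dots k+1}=g_{01}a_{1\dots k+1}+\sum_{r\geq1}(-1)^ra_{0\dots\hat r\dots k+1}.$$
On a $4$-simplex $\tau$ with barycentric coordinates $\lambda_i$, a cochain $a\in C^2(V)$ has the Whitney form
$$w_\tau(a)=2\sum_{i<j<k}g_{0i}a_{ijk}\,(\lambda_i\,d\lambda_j\wedge d\lambda_k-\lambda_j\,d\lambda_i\wedge d\lambda_k+\lambda_k\,d\lambda_i\wedge d\lambda_j).$$
Define quadratic forms on $C^2(V)$ and on $\cC(V)=C^2(V)\oplus C^3(V)$ by
$$Q_g(a)=\sum_\tau\mu_\tau\int_\tau\langle w_\tau(a)\wedge w_\tau(a)\rangle,\qquad B_g(a,u)=Q_g(a)+2\langle\delta_ga,u\rangle.$$
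Both depend smoothly on $g$. If $g$ is flat, the simplicial de Rham theorem~\cite{Wh} shows that $Q_g$ induces on cocycles the cup product form of $H^2(W,\partial W;g)$. Write $b^\pm$ for the numbers of positive and negative squares of this form, and $\sigma_g(W)=b^+-b^-$. We regard $B_g$ as a self-adjoint operator and denote by $\cN(g)$ the sum of its negative eigenspaces.

\begin{lem}\label{rank}
Let $g$ be flat and $n=\dim V$. Define $d(g)$ by
$$2d(g)=-n\chi(W)-\sigma_g(W)+\dim H^0(\partial W;g)-\dim H^1(\partial W;g).$$
Then $\dim\cN(g)=d(g)+n(n_2-n_1)$, and the rank of $B_g$ depends only on $g|_A$. Consequently, over any continuous family of flat connections which agree on $A$, the spaces $\cN(g)$ form a vector bundle.
\end{lem}

\begin{proof}
Write $h^i=\dim H^i(W,\partial W;g)$, and let $r$ be the rank of $\delta_g:C^2(V)\to C^3(V)$. Since $h^0=0$, the space of $2$-coboundaries has dimension $nn_1-h^1$. Hence
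$$r=n(n_2-n_1)+h^1-h^2.$$
Take the sum of $\operatorname{im}\delta_g\subset C^3(V)$ and a complement to the cocycles in $C^2(V)$. On this subspace $B_g$ is nondegenerate, with $r$ positive and $r$ negative squares. On its $B_g$-orthogonal complement, $B_g$ is isomorphic to the sum of a zero form and the restriction of $Q_g$ to the cocycles. So $B_g$ has $b^++r$ positive and $b^-+r$ negative squares.

Suppressing the coefficients $g$, we have an exact sequence
$$0\to H^0(W)\to H^0(\partial W)\to H^1(W,\partial W)\to H^1(W)\to H^1(\partial W)\to H^2(W,\partial W)\to I\to0,$$
where $I\subset H^2(W)$ has dimension $b^++b^-$. Duality gives
$$n\chi(W)=-h^1+h^2-\dim H^1(W)+\dim H^0(W).$$
Combining the two, we obtain
$$b^++b^-+2(h^1-h^2)=-n\chi(W)+\dim H^0(\partial W)-\dim H^1(\partial W).$$
This proves the assertions about $\dim\cN(g)$ and the rank. In a family of self-adjoint operators of constant rank, the negative eigenvalues stay locally bounded away from zero, which proves the last assertion.
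\end{proof}

We write $\R$ for the trivial connection of rank one, and we view $\C_\psi$ as a connection of real rank two. If $\psi$ is nontrivial on each boundary component, then
\begin{equation}\label{dpsi}
d(\C_\psi)=-\chi(W)-\sigma_\psi(W)-\sum_i\eta(\Sigma_i,\psi).
\end{equation}
For any $\psi$, Equation~(\ref{cg}) shows that $d(\C_\psi)$ depends only on the restriction of $\psi$ to $\partial W$.

Now represent $\psi$ by a $U(1)$-valued simplicial cocycle $c$.

\begin{defn}
Let $\cU$ be the set of assignments $U_{ij}=U_{ji}^{-1}\in U(2)$ such that $\det U_{ij}=c_{ij}$ on all edges, and $U_{ij}=\diag(c_{ij},1)$ on the edges of $A\cup\Gamma$. Set $U_{ii}=1$. Let $\cF\subset\cU$ consist of the {\it flat} assignments, those with $U_{ij}U_{jk}U_{ki}=1$ on all $2$-simplices.
\end{defn}

Thus $\cU\cong SU(2)^{n_1}$. The subset $\cF$ is compact and real algebraic, so it has finitely many components, each of them path connected. Let $\mathbb H=\R\cdot SU(2)$ be the quaternions, with inner product $\frac12\operatorname{Re}\tr(xy^*)$. Put $\g=\mathfrak{su}(2)\subset\mathbb H$ and $\mathbf i=\diag(i,-i)$. Each $U\in\cU$ gives a connection $\Ad U$ on $\g$, and we abbreviate the associated objects to $\delta_U$, $Q_U$, $B_U$. For $U$ near $\cF$, define the {\it curvature} $s=s(U)\in C^2(\g)$ by
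$$s_{ijk}=\log(U_{ij}U_{jk}U_{ki}).$$

The next lemma says that the curvature is almost isotropic.

\begin{lem}\label{isotropic}
There is a constant $C$ such that, for all $U$ in a neighborhood of $\cF$,
$$|\delta_Us|\leq C|s|^2\qquad\text{and}\qquad|Q_U(s)|\leq C|s|^3.$$
\end{lem}

\begin{proof}
On a simplex $\tau$, write $U_{0i}U_{ij}U_{j0}=\exp b_{ij}$ with $b_{ij}=-b_{ji}\in\g$ and $b=O(|s|)$. Then
\begin{equation}\label{db}
\Ad(U_{0i})s_{ijk}=\log(e^{b_{ij}}e^{b_{jk}}e^{b_{ki}})=(\delta b)_{ijk}+O(|s|^2),
\end{equation}
where $\delta$ is the untwisted coboundary. Since $\delta\delta b=0$, the first estimate follows.

For the second we use a relative Chern number. Parametrize each simplex by the coordinates $y_i=\sqrt{\lambda_i}$ on the unit sphere. Consider the Hermitian block matrix $H=(y_iy_jU_{ij})$, whose blocks are indexed by pairs of vertices of $\Delta$ and are zero when $y_iy_j=0$. Over $\tau$, conjugation by the constant unitary matrix with diagonal blocks $U_{0i}$ turns its nonzero part into
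$$(y_iy_je^{b_{ij}})=ff^*+H_1+O(|s|^2).$$
Here $f$ is the block column $(y_iI)_i$ and $H_1=(y_iy_jb_{ij})$. Since $f^*f=I$, for small $|s|$ the matrix $H$ has two eigenvalues near $1$, and all the others are near $0$.

The eigenspaces of the two large eigenvalues span a plane. This defines a map $P_U$ from $\Delta$ to a Grassmannian of complex two-planes. It is smooth in $(U,y)$ over each simplex, and $P_U|_A$ is independent of $U$. Let $\Omega$ be the curvature of the standard connection on the tautological bundle, and put
$$\kappa(U)=\int_\mu P_U^*\tr(\Omega\wedge\Omega).$$
The form $\tr(\Omega\wedge\Omega)$ is closed and $\partial\mu$ lies in $A$. By Stokes' theorem, $\kappa$ is locally constant.

We compute $\kappa$ to leading order. Note that $f^*H_1f=\sum\lambda_i\lambda_jb_{ij}=0$. First-order perturbation of the spectral projection therefore gives an orthonormal frame for the plane over $\tau$ of the form $f'=f+H_1f+O(|s|^2)$. Its blocks are
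$$f'_i=y_i(I+\beta_i)+O(|s|^2),\qquad\beta_i=\sum_j\lambda_jb_{ij}=-\beta_i^*.$$
The errors are smooth functions of $(y,b)$ vanishing to second order at $b=0$, so the same estimates hold for their $y$-derivatives. The connection form in this frame is
$$f'^*df'=\sum_i\lambda_i\,d\beta_i+O(|s|^2)=\sum_{i<j}b_{ij}(\lambda_i\,d\lambda_j-\lambda_j\,d\lambda_i)+O(|s|^2).$$
The main term is the Whitney form of $b$, whose differential is the Whitney form of $\delta b$. By~(\ref{db}), the curvature is $w_\tau(s)+O(|s|^2)$. Hence
$$\kappa(U)=-2Q_U(s)+O(|s|^3).$$
In particular $\kappa$ vanishes on $\cF$. Being locally constant, it vanishes near $\cF$, and the second estimate follows.
\end{proof}

The diagonal elements of $\cF$ have the form $U=\diag(c\xi,\xi^{-1})$, where $\xi$ is a $U(1)$-valued cocycle which is trivial on $A\cup\Gamma$. They correspond bijectively to the elements of $H^1(W,\partial W;U(1))$. For such $U$, the splitting of $\g$ into diagonal and off-diagonal matrices gives
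$$\Ad U=\R\oplus\C_{\psi\xi^2},\qquad\cN(\Ad U)=\cN(\R)\oplus\cN(\C_{\psi\xi^2}).$$
The complex structure on the second summand is left multiplication by $\mathbf i$. Fix an orientation of $\cN(\R)$. Together with the complex orientation of the second summand, it defines the {\it standard orientation} of $\cN(\Ad U)$.

\begin{lem}\label{orient}
Let $\cF_0$ be a component of $\cF$ containing a diagonal element. The bundle $\cN(\Ad U)$ over $\cF_0$ has an orientation which is standard at every diagonal element.
\end{lem}

\begin{proof}
Let $\gamma$ be a path in $\cF$ between diagonal elements $U_0$ and $U_1$, which may coincide. It suffices to show that transport along $\gamma$ preserves the standard orientation.

A pair $(U,U')\in\cF\times\cF$ defines a flat connection on $\mathbb H$ by $x\mapsto U_{ij}\,x\,(U'_{ij})^{-1}$. This map preserves $\mathbb H$ because $\det U_{ij}=\det U'_{ij}$. All these connections agree on $A$. By Lemma~\ref{rank}, their negative spaces $\cN(U,U')$ form a vector bundle over $\cF\times\cF$.

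When $U$ is diagonal, left multiplication by $\mathbf i$ is an isometry of $\mathbb H$ commuting with the connection. It makes $\cN(U,U')$ a complex vector space, and so defines an orientation $o_L$. When $U'$ is diagonal, right multiplication by $\mathbf i$ similarly defines an orientation $o_R$.

Suppose both are diagonal, with cocycles $\xi$ and $\xi'$. The two complex structures agree on the diagonal matrices in $\mathbb H$ and are opposite on the off-diagonal ones. The latter carry the local system $\C_{\psi\xi\xi'}$. Thus
$$o_L=(-1)^mo_R,\qquad m=\dim_\C\cN(\C_{\psi\xi\xi'}).$$
Since $\psi\xi\xi'$ agrees with $\psi$ on $\partial W$, Lemma~\ref{rank} and~(\ref{cg}) show that $m$ is independent of $\xi$ and $\xi'$.

The path $(\gamma,\gamma)$ is homotopic, relative to its ends, to $(\gamma,U_0)$ followed by $(U_1,\gamma)$. The first of these preserves $o_R$ and the second preserves $o_L$. The sign $(-1)^m$ occurs twice, at $(U_0,U_0)$ and at $(U_1,U_0)$, so $(\gamma,\gamma)$ preserves $o_L$.

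Along $(\gamma,\gamma)$, the splitting $\mathbb H=\R\cdot1\oplus\g$ gives $\cN(U,U)=\cN(\R)\oplus\cN(\Ad U)$, and the first summand is constant. At both ends, $o_L$ is the product of the complex orientation of the fixed space $\cN(\R)\otimes\C$ and that of the off-diagonal part. Therefore $\gamma$ preserves the standard orientation.
\end{proof}

The last lemma is the usual count of reducibles.

\begin{lem}\label{count}
Let a circle $S$ act smoothly on an oriented smooth manifold $N$, freely outside the fixed set. Let $E\to N$ be an oriented equivariant vector bundle, and let $\phi$ be a smooth equivariant section with compact zero set. Assume that at each fixed zero $x$,
$$T_xN=(T_xN)^S\oplus\C^a,\qquad E_x=E_x^S\oplus\C^b,$$
with $S$ acting by scalar multiplication on the complex summands, and that $d\phi:(T_xN)^S\to E_x^S$ is an isomorphism. Orient the fixed summands using the complex orientations of the others, and let $\varepsilon(x)$ be the sign of this isomorphism. If $\dim N>\rk E$, then $\sum_x\varepsilon(x)=0$.
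\end{lem}

\begin{proof}
The fixed zeros are isolated, hence finite in number. We may assume there is one, so that $\dim N-\rk E=2k$ with $k=a-b>0$. In an equivariant chart around each $x$, add to $\phi$ a complex linear map $\C^a\to\C^b$, multiplied by an invariant cutoff function, so as to make $d\phi_x$ surjective. This does not change $\phi$ on the fixed set. The section is now transverse to zero near each $x$. The action is free near all other zeros, so a compactly supported perturbation in the quotient makes it transverse everywhere.

The zero set is then a closed oriented $2k$-manifold on which $S$ acts freely, except at the points $x$. The tangent space at $x$ is $\C^k$, with $\varepsilon(x)$ times its complex orientation. Remove small invariant balls around these points and divide by $S$. The result is a compact oriented manifold with boundary $\pm\bigsqcup_x\varepsilon(x)\,\C P^{k-1}$. It carries a circle bundle which restricts to the Hopf bundle on each boundary component. The $(k-1)$st power of the Euler class of this bundle evaluates to zero on the total boundary, so $\sum\varepsilon(x)=0$.
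\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We describe $\cF$ as the zero set of a section whose index is $d(\Ad U)$. Lemma~\ref{count} will then show that this index cannot be too large.

Let $T\subset SU(2)$ be the diagonal circle. Let $G$ be the torus of functions $t$ from the vertices to $T$ which are constant on each component of $A\cup\Gamma$. It acts on $\cU$ by $U_{ij}\mapsto t_iU_{ij}t_j^{-1}$. It acts on $C^k(\g)$ by conjugating each value by $t$ at the first vertex of the simplex. The curvature $s$ and the forms $B_U$ are equivariant.

\textit{Step 1. Discard the negative directions from the equation $s=0$.}

By Lemma~\ref{rank} and compactness, there is $\epsilon>0$ such that $B_U$ has no eigenvalue in $[-2\epsilon,0)$ for $U\in\cF$. Choose an invariant open neighborhood $\cU_0$ of $\cF$ on which Lemma~\ref{isotropic} holds, $3C|s|<\epsilon$, and $-\epsilon$ is never an eigenvalue of $B_U$. Let $E_U\subset\cC(\g)$ be the sum of the eigenspaces of $B_U$ with eigenvalue greater than $-\epsilon$. These spaces form a smooth equivariant bundle, and $E_U=\cN(\Ad U)^\perp$ for $U\in\cF$. Pull this bundle back to $N=\cU_0\times C^3(\g)$, and define a section by orthogonal projection:
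$$\phi(U,u)=\pr_{E_U}(s(U),u).$$

Suppose $\phi(U,u)=0$. Then $v=(s,u)$ lies in $E_U^\perp$, so $B_U(v)\leq-\epsilon|v|^2$. On the other hand, Lemma~\ref{isotropic} gives
$$|B_U(v)|\leq C|s|^3+2C|s|^2|u|\leq3C|s|\,|v|^2.$$
Thus $v=0$. The zero set of $\phi$ is therefore the compact set $\cF\times\{0\}$.

Let $\cF_0$ be the component of $\cF$ containing $\diag(c,1)$. Replace $\cU_0$ by a small invariant neighborhood of $\cF_0$ which misses the other components. We may assume that $E$ has constant rank. Using Lemma~\ref{orient} and a fixed orientation of $\cC(\g)$, we orient $E$ over $\cF_0$, and we may assume that this orientation extends over $N$. Since $\dim N=3(n_1+n_3)$ and $\dim\cC(\g)=3(n_2+n_3)$, Lemma~\ref{rank} gives
\begin{equation}\label{index}
\dim N-\rk E=d(\R)+d(\C_\psi).
\end{equation}

\textit{Step 2. Linearize at the diagonal zeros.}

Let $C^1_\Gamma(V)\subset C^1(V)$ be the subspace of cochains vanishing on $\Gamma$. The charts $b\mapsto(e^{b_{ij}}U_{ij})_{i<j}$ trivialize $TN$, with fiber $C^1_\Gamma(\g)\oplus C^3(\g)$. We orient $N$ by this trivialization.

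Let $U\in\cF_0$ be diagonal. The constant functions in $G$ fix $(U,0)$. They act on the tangent space and on $E_U$ through the circle $T/\{\pm1\}$, trivially on diagonal values and by scalar multiplication on off-diagonal values. The restriction of $d\phi$ to the fixed summands is
$$\Phi:C^1_\Gamma(\R)\oplus C^3(\R)\to\cN(\R)^\perp,\qquad\Phi(b,u)=\pr(\delta b,u).$$
This map does not depend on $U$. Neither does the orientation of its source, nor, by Lemma~\ref{orient}, that of its target.

By Lemma~\ref{rank}, $\Phi$ has index $d(\R)$. If $\Phi(b,u)=0$, then $(\delta b,u)$ lies in $\cN(\R)$, where $B_\R$ is negative definite. But $B_\R(\delta b,u)=0$, because $\delta b$ is a relative coboundary. So $\delta b=0$ and $u=0$. Hence $\ker\Phi$ is the space of cocycles in $C^1_\Gamma(\R)$, and
\begin{equation}\label{kernel}
\ker\Phi\cong H^1(W,\partial W;\R).
\end{equation}

\textit{Step 3. Prove (a).}

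Here $\chi(W)=1+b_2(W)$ and $\sigma(W)=-b_2(W)$, so $d(\R)=0$. Also $H^1(W,\partial W;\R)=0$. Thus $\Phi$ is an isomorphism.

The boundary is connected, so $G=T$. An element of $T$ other than $\pm1$ commutes only with diagonal matrices. Therefore $S=T/\{\pm1\}$ acts on $N$ freely outside its fixed set, and the fixed zeros of $\phi$ are the diagonal elements of $\cF_0$. There is at least one of these, and by Step 2 they all have the same sign. Lemma~\ref{count} forces $\dim N\leq\rk E$. By~(\ref{index}), (\ref{dpsi}) and~(\ref{cg}),
$$0\geq d(\C_\psi)=-1-b_2(W)-\sigma_\psi(W)-\eta(\Sigma,\alpha)=-1-\sigma(\Sigma,\alpha)-\eta(\Sigma,\alpha).$$
If $W$ is a rational homology ball, the same argument applies to $-W$, and we obtain~(\ref{cgineq}).

\textit{Step 4. Prove (b).}

Here $\chi(W)=\sigma(W)=0$ and $\sigma_\psi(W)=\sigma(\Sigma_1,\psi)-\sigma(\Sigma_0,\psi)$.

Suppose first that $\psi^2=1$. The mod $2$ reduction of $\Z_\psi$ is untwisted, so $H^*(W,\Sigma_0;\Z_\psi)$ is finite. The map $H^2(W,\partial W;\C_\psi)\to H^2(W;\C_\psi)$ factors through $H^2(W,\Sigma_0;\C_\psi)=0$. Hence $\sigma_\psi(W)=0$.

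Now let $\psi^2\neq1$. We have $d(\R)=1$ and $G=T_0\times T_1$, with one factor for each boundary component. Some edge joins the two components of $A\cup\Gamma$, so $T_1$ acts freely on $N$. The oriented bundle $E$ and its section descend to the oriented manifold $N'=N/T_1$. Since $(-1,-1)\in G$ acts trivially, the circle $S=T_0/\{\pm1\}$ acts on these quotients. By~(\ref{index}), $\dim N'-\rk E=d(\C_\psi)$.

Suppose that $(t_0,t_1)$ fixes $(U,u)$, with $t_0\neq\pm1$. An edge joining the two components shows that $t_1$ is conjugate to $t_0$, so $t_1=t_0^{\pm1}$. If $t_1=t_0$, then $(U,u)$ is diagonal. If $t_1=t_0^{-1}$, then $(U,u)$ becomes diagonal after the gauge transformation equal to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on the second component and to the identity on the first. In either case a whole circle $\{(t,t^{\pm1})\}$ fixes $(U,u)$. So $S$ acts on $N'$ freely outside its fixed set.

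The second case does not occur for flat $U$. If it did, the ratio of the two diagonal entries would be a character of $H_1(W)$ restricting to $\psi$ on $\Sigma_0$ and to $\psi^{-1}$ on $\Sigma_1$. Both inclusions are isomorphisms on $H_1$, so this would force $\psi^2=1$.

The fixed zeros in $N'$ therefore come from diagonal flat connections. These are parametrized by $H^1(W,\partial W;U(1))\cong U(1)$ and form a single $T_1$-orbit. By~(\ref{kernel}), $\ker\Phi$ is the tangent line to this orbit. As $\Phi$ has index one, it is surjective. Thus Lemma~\ref{count} applies on $N'$, with exactly one fixed zero, and $d(\C_\psi)\leq0$. By~(\ref{dpsi}), this says
$$-\sigma_\psi(W)\leq\eta(\Sigma_0,\psi)+\eta(\Sigma_1,\psi).$$
Reversing the orientation of $W$ completes the proof.
\end{proof}

\section{Signature defects of dihedral covers}\label{dihedral}

We turn to Theorem~\ref{formula}. Let $p>1$ be odd, and let $D_p$ be the dihedral group of order $2p$. A {\it $p$-coloring} of $K$ is a surjection $\rho:\pi_1(S^3-K)\to D_p$. Meridians are sent to reflections.

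Let $Y$ be a closed four-manifold, and let $B\subset Y$ be a closed surface which is locally flat except for one cone point with link $K$. Let $Y^\circ$ be the complement of an open cone neighborhood of this point. Suppose that $\rho$ extends to $\pi_1(Y-B)$, sending all meridians to reflections. Let $X^\circ\to Y^\circ$ be the resulting $p$-fold irregular branched cover, so that $\partial X^\circ=M$. By~\cite[Theorem 2]{GKS},
\begin{equation}\label{xi}
\sigma(X^\circ)=p\,\sigma(Y)-\frac{p-1}{4}e(B)-\Xi_p(K,\rho),
\end{equation}
where $e(B)$ is the normal Euler number. The left side equals the intersection homology signature of the singular cover of $Y$. We say that $\Xi_p(K,\rho)$ is {\it defined} if such a pair $(Y,B)$ exists, and we take~(\ref{xi}) as its definition. We orient $S^3$ as $\partial Y^\circ$. The opposite convention changes only the sign of $\Xi_p$.

\begin{proof}[Proof of Theorem~\ref{formula}]
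Let $\widehat X$ be the regular $D_p$-cover of $Y^\circ$ branched along $B\cap Y^\circ$, and let $Y_2=\widehat X/\Z_p$ be the double branched cover. The cover $\widehat X\to Y_2$ is unbranched, and it is classified by a character extending $\alpha$, which we also call $\alpha$. There is a decomposition
$$H^2(\widehat X,\partial\widehat X;\C)=\bigoplus_{j=0}^{p-1}H^2(Y_2,\Sigma;\C_{\alpha^j}),$$
orthogonal for the Hermitian intersection form. The manifold $X^\circ$ is the quotient of $\widehat X$ by a reflection. By transfer, its intersection form is a positive multiple of the form on the invariant subspace. The reflection interchanges the summands $j$ and $p-j$ isometrically, and its invariants in the summand $j=0$ are the cohomology of $(Y^\circ,\partial Y^\circ)$. Using~(\ref{cg}), we get
$$\sigma(X^\circ)=\sigma(Y)+\sum_{j=1}^{(p-1)/2}\sigma_{\alpha^j}(Y_2)=\sigma(Y)+\frac{p-1}{2}\sigma(Y_2)+\sum_{j=1}^{(p-1)/2}\sigma(\Sigma,\alpha^j).$$

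To compute $\sigma(Y_2)$, replace the cone in $B$ by a pushed-in Seifert surface for $K$. This gives a locally flat surface in $Y$ with normal Euler number $e(B)$. The double cover of $B^4$ branched along the Seifert surface has signature $\sigma(K)$~\cite{KT}. A double cover of $Y$ branched along a closed locally flat surface of Euler number $e$ has signature $2\sigma(Y)-e/2$, by~\cite[Theorem 1]{GKS}. Novikov additivity now gives
$$\sigma(Y_2)-\sigma(K)=2\sigma(Y)-\tfrac12e(B).$$
Substituting and comparing with~(\ref{xi}) proves the first formula.

The same transfer argument on the boundary gives
$$H^1(M;\C)\cong H^1(S^3;\C)\oplus\bigoplus_{j=1}^{(p-1)/2}H^1(\Sigma;\C_{\alpha^j}),$$
which is the second formula.
\end{proof}

\section{A slice obstruction}\label{obstruction}

We now deduce Theorem~\ref{slice}, using two facts from~\cite{CG}. For a prime power $q$, the $q$-fold cyclic cover of $B^4$ branched along a slice disk is a $\Z_q$-homology ball, and hence a rational homology ball. If $\Sigma$ bounds a rational homology ball $W$, the image of $H_1(\Sigma)$ in $H_1(W)$ has order $|H_1(\Sigma)|^{1/2}$. Note also that, since $U(1)$ is divisible, a character of $H_1(\Sigma)$ extends to $H_1(W)$ exactly when it is trivial on the kernel of $H_1(\Sigma)\to H_1(W)$.

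A character of order $p$ may extend over $W_D$ only as a character of larger order. In that case the coloring does not extend over $D$, so we check that its defect is still defined.

\begin{lem}\label{defined}
If the character of $\rho$ is trivial on $H_D$, then $\Xi_p(K,\rho)$ is defined.
\end{lem}

\begin{proof}
The group $H_1(W_D)$ has odd order, so $\alpha$ extends to a character of odd order $p'$, a multiple of $p$. The covering involution acts on $H_1(W_D)$ by $-1$, because $H_1(B^4)=0$. The quotient of $\pi_1(B^4-D)$ by the square of a meridian is $\pi_1(W_D)\rtimes\Z_2$. It follows that $\rho$ extends to a homomorphism $\pi_1(B^4-D)\to D_{p'}\supset D_p$.

The disk $D$ has a normal bundle~\cite[Section 9.3]{FQ}, and its exterior is bounded by the zero surgery $S^3_0(K)$. So the class of $(S^3_0(K),\rho)$ in $H_3(D_p)$ dies in $H_3(D_{p'})$. Now $H_3(D_p)=H_3(\Z_2)\oplus H_3(\Z_p)$, and likewise for $p'$. An inclusion of finite cyclic groups is injective on $H_3$. Hence the class is already zero in $H_3(D_p)=\Omega_3(BD_p)$.

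Choose a connected four-manifold over $BD_p$ bounded by $(S^3_0(K),\rho)$, and attach a $2$-handle to undo the surgery. The result is a manifold $Y^\circ$ with boundary $S^3$, in which $K$ bounds the cocore of the handle. The coloring extends over the complement of this disk. Coning off $(S^3,K)$ gives the required pair $(Y,B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{slice}]
For $1\leq j\leq\frac{p-1}{2}$, the character $\alpha^j$ is nontrivial and extends over the rational homology ball $W_D$. Also $\sigma(K)=0$. Lemma~\ref{defined} and Theorems~\ref{formula} and~\ref{main} give
$$|\Xi_p(K,\rho)|\leq\sum_{j=1}^{(p-1)/2}|\sigma(\Sigma,\alpha^j)|\leq\sum_{j=1}^{(p-1)/2}\bigl(1+\eta(\Sigma,\alpha^j)\bigr)=\frac{p-1}{2}+\rk H_1(M).$$

If $\rho$ extends over $D$, then $\alpha$ extends over $W_D$ and is trivial on $H_D$. If $K$ is $p$-colorable, then $p$ divides $|H_1(\Sigma)|=|H_1(\Sigma)/H_D|^2$. For square-free $p$, the group $H_1(\Sigma)/H_D$ therefore has a character of order $p$, and this gives a coloring of the required kind.

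For sharpness, let $K_p$ be the two-bridge knot with double branched cover $L=L(p^2,p-1)$. It is ribbon~\cite{CG,Lis}. Consider the Milnor fiber $\{xy=z^p-1\}$ of the $A_{p-1}$ singularity. It is homotopy equivalent to a wedge of $p-1$ two-spheres, and its intersection form is negative definite. The group $\Z_p$ acts on it freely by $(x,y,z)\mapsto(\zeta x,\zeta^{-1}y,\zeta z)$. The quotient is a rational homology ball bounded by $L$, whose fundamental group $\Z_p$ is a quotient of $\pi_1(L)$~\cite{Wahl}. For each nontrivial character of $\Z_p$, the twisted cohomology of this ball is concentrated in degree two. It has dimension one, by the Euler characteristic, and it is negative definite. Thus, if $\alpha$ is a character of $H_1(L)$ of order $p$, then
$$\sigma(L,\alpha^j)=-1,\qquad\eta(L,\alpha^j)=0\qquad(0<j<p).$$
The group $H_1(L)$ has only one subgroup of order $p$, so $\alpha$ is trivial on $H_D$ for any ribbon disk $D$ of $K_p$.

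Take the connected sum of $k+1$ copies of $K_p$, with the character $\alpha$ on each summand. Signatures add, and the Mayer--Vietoris sequence shows that each nontrivial power of the character has $\eta=k$. By Theorem~\ref{formula}, $|\Xi_p|=(k+1)\frac{p-1}{2}$ and $\rk H_1(M)=k\frac{p-1}{2}$.
\end{proof}

Theorem~\ref{main} applies equally to the other cyclic covers.

\begin{cor}
Let $D$ be a topological slice disk for $K$, and let $q$ be a prime power. Let $\Sigma_q$ and $W_q$ be the $q$-fold cyclic covers branched along $K$ and $D$. Every nontrivial character $\alpha$ of $H_1(\Sigma_q)$ which extends over $W_q$ satisfies $|\sigma(\Sigma_q,\alpha)|\leq1+\eta(\Sigma_q,\alpha)$, whatever its order.
\end{cor}

\begin{remk}
These results do not decide whether every slice knot is homotopy ribbon. Nor do they remove the ribbon hypothesis from the bounds of~\cite{CK} for surfaces of positive genus. The double branched cover of such a surface can be indefinite, and then $\Phi$ is not surjective for either orientation.
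\end{remk}

\subsection{Lens spaces}

Every character of a lens space has $\eta=0$. By~\cite[Proposition 2.12]{APS}, for a suitable generator $\nu$ of $H_1(L(m,q))$ and up to one universal sign,
\begin{equation}\label{cot}
\sigma(L(m,q),\alpha)=\frac1m\sum_{k=1}^{m-1}\cot\frac{\pi k}{m}\,\cot\frac{\pi kq}{m}\,\bigl(\alpha(\nu)^k-1\bigr).
\end{equation}
For $q=1$ and $\alpha(\nu)=e^{2\pi ir/m}$ with $0<r<m$, the right side equals $1-2r(m-r)/m$.

\begin{proof}[Proof of Corollary~\ref{lens}]
(a) Suppose that $L(m,q)$ and $L(m,q')$ are homology cobordant. We may assume $m>2$. By Theorem~\ref{main}(b), their invariants~(\ref{cot}) agree at all characters, under the induced isomorphism of first homology. It is classical that these invariants determine the lens space, and we include an argument.

Fourier inversion gives a unit $a\in\Z_m$ such that, with $b=aq'$,
$$\cot\frac{\pi k}{m}\,\cot\frac{\pi kq}{m}=\cot\frac{\pi ka}{m}\,\cot\frac{\pi kb}{m}\qquad(0<k<m).$$
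Put $x=e^{2\pi ik/m}$ and clear denominators. This yields
$$(x+x^q)(1+x^{a+b})=(x^a+x^b)(1+x^{1+q}),$$
which also holds for $x=1$. Hence we have an equality of multisets in $\Z_m$:
$$\{1,\ q,\ 1+a+b,\ q+a+b\}=\{a,\ b,\ a+1+q,\ b+1+q\}.$$
Write $\{u,v\}=\{1,q\}$. If $u=a$, cancellation leaves $\{v,2u+b\}=\{b,2u+v\}$. Since $2u\neq0$, we get $v=b$. The case $u=b$ is symmetric. If neither $1$ nor $q$ lies in $\{a,b\}$, then $\{1,q\}=\{a+1+q,b+1+q\}$, so $\{a,b\}=\{-q,-1\}$. In every case $q'=b/a=q^{\pm1}$ in $\Z_m$, as required.

(b) The linking form of $L(\ell^2,1)$ is metabolic. Suppose that a connected sum $\Sigma$ representing $\sum n_\ell[L(\ell^2,1)]$ bounds a rational homology ball $W$, and choose $\ell$ with $n_\ell\neq0$. The image of $H_1(\Sigma)$ in $H_1(W)$ has order divisible by $\ell$, so some character $\alpha$ of order $\ell$ extends over $W$. It is nontrivial on $k\geq1$ summands, all of them copies of $L(\ell^2,1)$ with the same orientation. Therefore $\eta(\Sigma,\alpha)=k-1$.

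On each of these summands $r=\ell j$ with $0<j<\ell$. The summand contributes $\pm(2j(\ell-j)-1)$ to $\sigma(\Sigma,\alpha)$, with the same sign each time. Hence
$$|\sigma(\Sigma,\alpha)|\geq3k>1+\eta(\Sigma,\alpha),$$
contradicting Theorem~\ref{main}(a).
\end{proof}

\begin{thebibliography}{99}

\bibitem{APS} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. \textbf{78} (1975).

\bibitem{BJ} D.~Borisov and D.~Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. \textbf{21} (2017).

\bibitem{CK} P.~Cahn and A.~Kjuchukova, \emph{The dihedral genus of a knot}, Algebr. Geom. Topol. \textbf{20} (2020).

\bibitem{CR} S.~Cappell and D.~Ruberman, \emph{Imbeddings and homology cobordisms of lens spaces}, Comment. Math. Helv. \textbf{63} (1988).

\bibitem{CG} A.~J. Casson and C.~McA. Gordon, \emph{Cobordism of classical knots}, \`A la recherche de la topologie perdue, Progr. Math. 62, Birkh\"auser, 1986.

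\bibitem{CGM} A.~Connes, M.~Gromov and H.~Moscovici, \emph{Conjecture de Novikov et fibr\'es presque plats}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{310} (1990).

\bibitem{Don} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. \textbf{26} (1987).

\bibitem{FS} R.~Fintushel and R.~Stern, \emph{Rational homology cobordisms of spherical space forms}, Topology \textbf{26} (1987).

\bibitem{FG} V.~Florens and P.~M. Gilmer, \emph{On the slice genus of links}, Algebr. Geom. Topol. \textbf{3} (2003).

\bibitem{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{GR} M.~Gerstenhaber and O.~S. Rothaus, \emph{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. U.S.A. \textbf{48} (1962).

\bibitem{GKS} C.~Geske, A.~Kjuchukova and J.~L. Shaneson, \emph{Signatures of topological branched covers}, arXiv:1901.05858.

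\bibitem{Gil} P.~M. Gilmer, \emph{On the slice genus of knots}, Invent. Math. \textbf{66} (1982).

\bibitem{GL} P.~M. Gilmer and C.~Livingston, \emph{On embedding 3-manifolds in 4-space}, Topology \textbf{22} (1983).

\bibitem{KT} L.~H. Kauffman and L.~R. Taylor, \emph{Signature of links}, Trans. Amer. Math. Soc. \textbf{216} (1976).

\bibitem{KL} S.-G. Kim and C.~Livingston, \emph{Nonsplittability of the rational homology cobordism group of 3-manifolds}, Pacific J. Math. \textbf{271} (2014).

\bibitem{Kj} A.~Kjuchukova, \emph{Dihedral branched covers of four-manifolds}, Adv. Math. \textbf{332} (2018).

\bibitem{KO} A.~Kjuchukova and K.~E. Orr, \emph{Extending quotients of knot groups over surfaces in $B^4$}, arXiv:2604.00460.

\bibitem{Lis} P.~Lisca, \emph{Lens spaces, rational balls and the ribbon conjecture}, Geom. Topol. \textbf{11} (2007).

\bibitem{Mat} G.~Mati\'c, \emph{$SO(3)$-connections and rational homology cobordisms}, J. Differential Geom. \textbf{28} (1988).

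\bibitem{OT} J.~Oh and R.~P. Thomas, \emph{Counting sheaves on Calabi--Yau 4-folds, I}, Duke Math. J. \textbf{172} (2023).

\bibitem{Rub} D.~Ruberman, \emph{Rational homology cobordisms of rational space forms}, Topology \textbf{27} (1988).

\bibitem{St} R.~Stees, \emph{Triple linking and rational homology cobordism}, arXiv:2511.03818.

\bibitem{Wahl} J.~Wahl, \emph{Smoothings of normal surface singularities}, Topology \textbf{20} (1981).

\bibitem{West} J.~E. West, \emph{Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk}, Ann. of Math. \textbf{106} (1977).

\bibitem{Wh} H.~Whitney, \emph{Geometric integration theory}, Princeton University Press, 1957.

\end{thebibliography}

\end{document}
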